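\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\ee}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\li}{li}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{Factors of the Eulerian polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Eulerian polynomial $A_n(z)$ is conjectured to be irreducible over the rationals, apart from the factor $z+1$ when $n$ is even. We show that this fails for at most $O((\log X)^{14+\ee})$ values of $n\le X$, and that for every large $n$ one irreducible factor contains all but $(\log n)^{2+\ee}$ of the zeros. The full conjecture remains open. The proofs combine the location of the zeros of the polylogarithm $\Li_{-n}$ with a count of algebraic points near a transcendental curve and a version of the Sylvester--Schur theorem for shifted primes.
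\end{abstract}

\section{Introduction}
The zeros of the Eulerian polynomials have been known to be real since the work of Frobenius \cite{Fro}, and Sobolev \cite{Sob} located them with an exponentially small error. Much less is known about them as algebraic numbers. An old conjecture, discussed in Section \ref{earlier}, asserts that the zeros other than $-1$ of each polynomial form a single Galois orbit. In this paper we prove that the conjecture holds outside a set of indices of polylogarithmic size.

For $n\in\Z_{\ge1}$ the Eulerian polynomial $A_n(z)$ is the numerator in the formula
\begin{equation}\label{def}
\Li_{-n}(z):=\sum_{j=1}^\infty j^nz^j=\frac{zA_n(z)}{(1-z)^{n+1}}\qquad(|z|<1),
\end{equation}
whose right side continues the polylogarithm $\Li_{-n}$ to all $z\neq1$. It is a monic polynomial of degree $n-1$ with integer coefficients, and these count the permutations of $n$ letters by their number of descents. When $n$ is even it vanishes at $-1$, so we put
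\[
A_n^*(z):=\begin{cases}A_n(z)&\text{if $n$ is odd,}\\ A_n(z)/(z+1)&\text{if $n$ is even.}\end{cases}
\]
Thus $A_3^*=z^2+4z+1$, $A_4^*=z^2+10z+1$ and $A_5^*=z^4+26z^3+66z^2+26z+1$. Irreducibility is always meant over $\Q$, and $p$ always denotes a prime.

\begin{conj}\label{conj}
The polynomial $A_n^*$ is irreducible for every $n\ge3$.
\end{conj}

\subsection{Main results}

We do not prove Conjecture \ref{conj} in full. Our first theorem shows that its counterexamples, if there are any, are extremely sparse.

\begin{theorem}\label{main}
For each $\ee>0$,
\[
\#\{3\le n\le X\ :\ A_n^*\text{ is reducible}\}=O_\ee\bigl((\log X)^{14+\ee}\bigr).
\]
\end{theorem}

In particular, the conjecture holds for almost all members of any set of integers whose counting function grows faster than $(\log X)^{15}$. Examples are the $k$th powers for fixed $k$, and the integers $\lfloor\exp(m^{1/16})\rfloor$. The second theorem has no exceptional set.

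\begin{theorem}\label{big}
Let $\ee>0$. For all sufficiently large $n$, the polynomial $A_n$ is the product of an irreducible polynomial and a polynomial of degree less than $(\log n)^{2+\ee}$.
\end{theorem}

Theorem \ref{big} is deduced from a statement about consecutive integers. The theorem of Sylvester and Schur says that among $d$ consecutive integers greater than $d$, one has a prime divisor greater than $d$. We need the same conclusion with divisors of the form $p-1$.

\begin{theorem}\label{shift}
Let $\ee>0$ and let $n$ be sufficiently large. For every integer $d$ with
\[
(\log n)^{2+\ee}\le d\le n/2
\]
there is a prime $p>d+1$ such that $p-1$ divides one of $n-1,n-2,\dots,n-d$.
\end{theorem}

Divisors of this kind are rare: by Erd\H os and Wagstaff \cite{EW}, the upper density of the integers having a divisor $p-1>d$ tends to zero as $d\to\infty$.

After some preliminaries in Section \ref{props}, Theorems \ref{shift} and \ref{big} are proved in Section \ref{shifted}. The proof of Theorem \ref{main} occupies Sections \ref{zeros} -- \ref{final}. By Theorem \ref{big}, a reducible $A_n^*$ has a zero of very small degree. This zero is exponentially close to a value of $-\exp(\pi\tan\pi\theta)$ at a rational $\theta$. We show that few algebraic numbers have this property, and that each of them is a zero of few Eulerian polynomials.

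\subsection{The irreducibility conjecture}\label{earlier}
The closest earlier work that we know of is Heidrich's study \cite{Hei} of the factorization of $A_n$, which produces an irreducible factor whose degree is about the largest prime below $n$. A proof of this fact is included after Proposition \ref{value}. The degree of the remaining factor is then bounded by a gap between primes, and so is $O(n^{0.525})$ by \cite{BHP}. The Riemann hypothesis would improve this only to $O(\sqrt n\log n)$. Theorem \ref{big} gives unconditionally, up to the $\ee$, the bound that Cram\'er's conjecture on prime gaps would give.

Several of our tools have a history. The plan of excluding factors of degree $d$ by means of a prime attached to $d$ consecutive integers is due to Schur \cite{Sch}; see \cite{BFLT} for later results in this tradition with exceptional sets. The location of the zeros of $A_n$ through the leading terms of Lipschitz's formula is the method of Sobolev \cite{Sob} and of Gawronski and Stadtm\"uller \cite{GS}, and we follow the account by O'Sullivan in \cite[Sect.\ 8.2]{OS}.

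The counting of points on transcendental curves with auxiliary polynomials begins with Bombieri and Pila \cite{BP}. Masser \cite{Mas} gave a version that yields polylogarithmic bounds and keeps track of the degrees of the points, and Boxall, Jones and Schmidt \cite{BJS} applied it to polynomial iteration. Habegger \cite{Hab} counted points near a transcendental set, with bounds of the form $H^\ee$ for height at most $H$ and fixed degree. We need a polylogarithmic bound for nearby points of growing degree, and we prove it directly for our curve in Section \ref{count}.

\section{Some properties of the Eulerian polynomials}\label{props}

The following facts are classical; see \cite{Fro} or \cite[Sect.\ 8.2]{OS}. We have $z^{n-1}A_n(1/z)=A_n(z)$, so that $A_n(0)=1$. The zeros of $A_n$ are simple and negative. Since they are paired by $z\mapsto1/z$, it follows that $A_n^*(-1)\ne0$. Also
\begin{equation}\label{frob}
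A_n(z)=\sum_{k=1}^nk!\,S(n,k)\,(z-1)^{n-k},
\end{equation}
where $S(n,k)$ is the Stirling number of the second kind. In particular $A_n(1)=n!$.

Let $v_p$ be any extension of the $p$-adic valuation to $\overline\Q$, with $v_p(p)=1$.

\begin{lemma}\label{val}
If $A_n(\lambda)=0$ then $v_p(\lambda-1)\le1/(p-1)$.
\end{lemma}
\begin{proof}
The number $k!\,S(n,k)$ counts surjections from $n$ points onto $k$ points, so
\[
c_k:=\frac{k!\,S(n,k)}{n!}=\sum_{\substack{j_1+\dots+j_k=n\\ j_1,\dots,j_k\ge1}}\frac1{j_1!\cdots j_k!}.
\]
Since $v_p(j!)\le(j-1)/(p-1)$ for $j\ge1$, we have $v_p(c_k)\ge-(n-k)/(p-1)$. Suppose $v_p(\lambda-1)>1/(p-1)$. Then in the sum $\sum_kc_k(\lambda-1)^{n-k}$ the term $k=n$ equals $1$ and all other terms have positive valuation. By \eqref{frob} this contradicts $A_n(\lambda)=0$.
\end{proof}

For a monic polynomial $G$, the Mahler measure $M(G)$ is the product of $\max\{1,|\lambda|\}$ over its zeros $\lambda$. For an algebraic integer $\lambda$ we write $M(\lambda)$ for the Mahler measure of its minimal polynomial.

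\begin{prop}\label{value}
Let $G\in\Z[z]$ be a monic divisor of $A_n$ of degree $d\ge1$. Then no prime $p>d+1$ divides $G(1)$, and
\begin{equation}\label{mahler}
\log M(G)\le d(\log d+c_0)
\end{equation}
for an absolute constant $c_0$. Moreover $G$ has a zero $\lambda$ with $\bigl|\log|\lambda|\bigr|\le2(\log d+c_0)$.
\end{prop}
\begin{proof}
The positive integer $G(1)$ is the product of the numbers $1-\lambda=1+|\lambda|$ over the zeros of $G$. Lemma \ref{val} gives $v_p(G(1))\le d/(p-1)$, which proves the first claim. With Mertens' estimate,
\[
\log M(G)\le\log G(1)\le d\sum_{p\le d+1}\frac{\log p}{p-1}\le d(\log d+c_0).
\]
Finally $|G(0)|=1$, so the sum of $\bigl|\log|\lambda|\bigr|$ over the $d$ zeros equals $2\log M(G)$.
\end{proof}

Any prime $p\le n$ divides $A_n(1)$, and so divides $G(1)$ for some irreducible factor $G$. Proposition \ref{value} then shows that $\deg G\ge p-1$. This is the large factor mentioned in Section \ref{earlier}. The next result lets smaller primes take part.

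\begin{prop}\label{cong}
Suppose $A_n$ has a monic divisor $G\in\Z[z]$ of degree $d\ge1$, and let $p>d+1$. Then $p-1$ divides none of $n-1,\dots,n-d$.
\end{prop}
\begin{proof}
Suppose $p-1$ divides $n-r$ with $1\le r\le d$. Then $j^n\equiv j^r\pmod p$ for all $j$, and \eqref{def} gives
\[
A_n(z)\equiv(1-z)^{n-r}A_r(z)\pmod p.
\]
By Proposition \ref{value}, $G$ is prime to $1-z$ modulo $p$. Hence $G$ divides $A_r$ modulo $p$. This is impossible because $A_r$ is monic of degree $r-1<d$.
\end{proof}

\section{Shifted prime divisors of consecutive integers}\label{shifted}

In this section we prove Theorems \ref{shift} and \ref{big}. Besides the prime number theorem, we use two results on primes. The first is Huxley's theorem \cite{Hux} that, for fixed $\vartheta>7/12$ and large $x$, the interval $(x-x^\vartheta,x]$ contains a prime. The second is the Bombieri--Vinogradov theorem \cite[Ch.\ 28]{Dav}, in the following form: for fixed $\delta,W>0$,
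\begin{equation}\label{bv}
\sum_{m\le x^{(1-\delta)/2}}E(x,m)\ll\frac{x}{(\log x)^W},\qquad
E(x,m):=\max_{2\le t\le x}\left|\pi(t;m,1)-\frac{\li(t)}{\varphi(m)}\right|.
\end{equation}

Fix $\ee>0$ and choose $\delta$ with
\begin{equation}\label{delta}
0<\delta<1/20,\qquad(2+\ee)(1/2-3\delta)>1.
\end{equation}
Let $d$ be large in terms of $\delta$, and set
\[
\LL:=\log d,\qquad K:=\lceil\LL^3\rceil,\qquad C:=15/\delta,\qquad Q:=d^{1/2-\delta}.
\]
By the prime number theorem and the pigeonhole principle, there is an $H\in[\LL^C,2\LL^C]$ such that the set $\PP$ of primes in $(H,H+K]$ satisfies
\[
\frac K{2\log H}\le\#\PP\le K.
\]
Put
\[
B:=d/H,\qquad h:=BK/H,\qquad I:=(B,B+h]\cap\Z,\qquad s:=\lceil2\LL/\log H\rceil.
\]
Then $h\le B$ and
\begin{equation}\label{ab}
d<ab\le d(1+K/H)^2\le d+3KB\qquad(a\in\PP,\ b\in I).
\end{equation}
Call $b\in I$ {\em rich} if $ab+1$ is prime for at least $s$ values of $a\in\PP$.

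\begin{lemma}\label{rich}
At least $Q/\LL$ of the primes $q\in(Q,2Q]$ divide a rich number.
\end{lemma}
\begin{proof}
For a prime $q\in(Q,2Q]$, count the pairs $(a,b)\in\PP\times I$ with $q\mid b$ and $ab+1$ prime. For each $a$ these correspond to the primes congruent to $1$ modulo $aq$ in $(aB+1,aB+ah+1]$. This interval lies in $[2,2d]$, so the number of pairs is at least
\begin{equation}\label{pairs}
\frac{h\cdot\#\PP}{q\log2d}-2\sum_{a\in\PP}E(2d,aq).
\end{equation}
The first term is $\gg d/(Q\LL^{2C+1})$. The moduli $aq$ are distinct and at most $(2d)^{(1-\delta)/2}$. Hence \eqref{bv} with $W=2C+3$ shows that, for all but $O(Q/\LL^2)$ primes $q$, the expression \eqref{pairs} is at least half of its first term.

For such a $q$, the set $I$ contains at most $2h/q$ multiples of $q$. One of them therefore occurs in at least
\[
\frac{\#\PP}{4\log2d}\ge\frac{\LL^2}{9\log H}\ge s
\]
pairs. Since $(Q,2Q]$ contains more than $2Q/\LL$ primes, the lemma follows.
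\end{proof}

The idea of the next proof is that a counterexample $n$ forces many of the points $(b,\,-n\bmod b)$, with $b$ rich, onto one line. The corresponding numbers $b$ then have a common multiple that is too small.

\begin{proof}[Proof of Theorem \ref{shift}]
Suppose first that $d\ge n^{3/5}$. By Huxley's theorem there is a prime $p$ with $n-n^{3/5}+1<p\le n$. Then $p>n/2+1\ge d+1$, and $p-1$ is itself one of $n-1,\dots,n-d$.

Now let $(\log n)^{2+\ee}\le d<n^{3/5}$ and suppose that no prime has the required property. For $b\in I$ write
\[
c(b):=\lceil n/b\rceil,\qquad j(b):=b\,c(b)-n,\qquad\text{so that}\quad0\le j(b)<b.
\]
Let $a\in\PP$ be such that $ab+1$ is prime. This prime exceeds $d+1$, so the least positive residue $r$ of $n$ modulo $ab$ exceeds $d$. By \eqref{ab}, the number $n+ab-r$ is a multiple of $ab$ in $[n,n+3KB)$. Writing it as $b(c(b)+k)$, we find an integer $k$ with
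\begin{equation}\label{pattern}
c(b)\equiv-k\pmod a,\qquad0\le k<3K.
\end{equation}
For each rich $b$ choose $s$ such primes $a$, and call the resulting set of $s$ pairs $(a,k)$ the {\em pattern} of $b$. Since $s\le1+2\LL/(C\log\LL)$, the number of patterns is at most
\[
(3K^2)^s\le\LL^{7s}\le\LL^7d^{14/C}\le d^\delta.
\]

Put $m:=d^{1/2-3\delta}$. By Lemma \ref{rich} there is a set $\BB$ of rich numbers, all with the same pattern, such that at least $Q/(\LL d^\delta)\ge4m$ primes in $(Q,2Q]$ divide a member of $\BB$. Each member is less than $d<Q^3$, and so has at most two of these prime factors. Therefore $\#\BB\ge2m$.

The product $\Pi$ of the $s$ primes in the common pattern satisfies $\Pi\ge H^s\ge d^2$. By \eqref{pattern}, $c(b)$ has the same residue $\kappa$ modulo $\Pi$ for all $b\in\BB$, and so
\[
j(b)\equiv\kappa b-n\pmod\Pi\qquad(b\in\BB).
\]
Let $b_1$ and $b_2$ be the least and greatest members of $\BB$. For $b\in\BB$, the integer
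\begin{equation}\label{det}
(b_2-b_1)\bigl(j(b)-j(b_1)\bigr)-(b-b_1)\bigl(j(b_2)-j(b_1)\bigr)
\end{equation}
is divisible by $\Pi$ and has absolute value at most $4B^2<d^2$. Hence it is zero. Reducing \eqref{det} modulo $b$, and using $j(b)\equiv-n\pmod b$, we see that every $b\in\BB$ divides
\[
\Omega:=(b_2-b_1)n+j(b_1)b_2-j(b_2)b_1.
\]
Here $m\le b_2-b_1\le n/2$. Also $(b_2-b_1)n\ge md^{5/3}>d^2$, while $|j(b_1)b_2-j(b_2)b_1|<d^2$. It follows that $0<\Omega\le n^2$. But $\Omega$ has at least $4m$ distinct prime factors, so $2^{4m}\le n^2$ and $m<\log n$. This contradicts \eqref{delta} and the lower bound on $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{big}]
Put $d_0:=(\log n)^{2+\ee}$. By Proposition \ref{cong} and Theorem \ref{shift}, $A_n$ has no divisor in $\Z[z]$ with degree in $[d_0,n/2]$. If all its irreducible factors had degree less than $d_0$, some product of them would have degree in $[d_0,2d_0]$. So one irreducible factor has degree at least $d_0$, and hence greater than $n/2$. The complementary factor has degree less than $n/2$, and hence less than $d_0$.
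\end{proof}

\section{Zeros of $A_n$ of small degree}\label{zeros}

From now on we fix $\ee\in(0,1)$ and take $X$ sufficiently large in terms of $\ee$. Define the integers
\begin{equation}\label{params}
\ell:=\lceil\log X\rceil,\quad D:=\lceil\ell^{2+\ee}\rceil,\quad Y:=\lceil\log D\rceil,\quad J:=D^6Y^{11}\ell,\quad Z:=4Y^2\ell J.
\end{equation}
All of them tend to infinity with $X$. Call a negative real algebraic integer $\lambda\neq-1$ {\em small} if
\begin{equation}\label{small}
\deg\lambda\le D,\qquad M(\lambda)\le e^{2DY},\qquad\bigl|\log|\lambda|\bigr|\le\pi Y.
\end{equation}

\begin{lemma}\label{sep}
Suppose $\lambda\ne\lambda'$ and each of them is either small or equal to $-1$. Then $|\lambda-\lambda'|\ge e^{-5D^2Y}$.
\end{lemma}
\begin{proof}
The conjugates of the non-zero algebraic integer $\lambda-\lambda'$ are among the differences $\lambda_i-\lambda'_j$ of conjugates of $\lambda$ and $\lambda'$. Each has absolute value at most $2\max\{1,|\lambda_i|\}\max\{1,|\lambda'_j|\}$. Taking the norm gives $1\le|\lambda-\lambda'|\,2^{D^2}M(\lambda)^DM(\lambda')^D$.
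\end{proof}

\subsection{Location of the zeros}
Set
\[
f(\theta):=-\exp(\pi\tan\pi\theta),\qquad r_0:=\frac12-\frac1{4Y},\qquad r_1:=\frac12-\frac1{8Y}.
\]
The Taylor coefficients of $\tan$ are non-negative, so $|\tan\pi\theta|\le\cot(\pi/(8Y))\le8Y/\pi$ for complex $\theta$ with $|\theta|\le r_1$. With Cauchy's estimate we obtain
\begin{equation}\label{fbound}
|f(\theta)|\le e^{8Y}\quad(|\theta|\le r_1),\qquad|f'(\theta)|\le8Ye^{8Y}\quad(|\theta|\le r_0),\qquad\frac{r_0}{r_1}\le1-\frac1{4Y}.
\end{equation}

Let $\lambda$ be small and write $\lambda=-e^{-\pi y}$, so that $|y|\le Y$. For odd $k\ge1$ use the polar coordinates
\[
y+ki=R_ke^{\pi i\beta_k},\qquad R_k=\sqrt{y^2+k^2},\qquad0<\beta_k<1.
\]
Then $\cot\pi\beta_k=y/k$. In particular
\begin{equation}\label{beta1}
\lambda=f(\beta_1-1/2),\qquad\left|\beta_1-\frac12\right|\le\frac12-\frac{\arctan(1/Y)}\pi\le\frac12-\frac{0.3}Y.
\end{equation}
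For $N\ge2$, Lipschitz's formula (see \cite[Sect.\ 8.2]{OS}) states that
\[
\frac{\pi^N}{(N-1)!}\Li_{1-N}(-e^{-\pi y})=2\Re\sum_{k\ge1,\ k\text{ odd}}\frac1{(y+ki)^N}\qquad(y\in\R).
\]
Hence $A_{N-1}(\lambda)=0$ if and only if
\begin{equation}\label{lip}
\sum_{k\ge1,\ k\text{ odd}}R_k^{-N}\cos(\pi N\beta_k)=0.
\end{equation}

Since $(R_1/R_3)^2=1-8/(9+y^2)$ and $(R_3/R_5)^2=1-16/(25+y^2)$, we have
\begin{equation}\label{ratio}
R_1/R_3\le e^{-3/Y^2},\qquad R_3/R_5\le e^{-3/Y^2}.
\end{equation}
The tails of \eqref{lip} are controlled by
\begin{equation}\label{tail}
\sum_{k\ge k_0,\ k\text{ odd}}R_k^{-N}\le R_{k_0}^{2-N}\sum_{k\ge3,\ k\text{ odd}}\frac1{k^2}\le Y^2R_{k_0}^{-N}\qquad(k_0=3,5).
\end{equation}
We will also use
\begin{equation}\label{cos}
|\cos\pi x|\ge2\operatorname{dist}(x,\Z+1/2)\qquad(x\in\R).
\end{equation}

\begin{prop}\label{locate}
Suppose $\lambda$ is small and $A_{N-1}(\lambda)=0$ with $Z<N\le X$. Then there is a rational number $\rho$ with
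\begin{equation}\label{rho}
N\rho\in\Z+1/2,\qquad|\beta_1-\rho|\le(R_1/R_3)^N\le e^{-12\ell J}.
\end{equation}
The number $\tau:=\rho-1/2$ has denominator at most $2X$ and satisfies
\begin{equation}\label{tau}
0<|\tau|\le r_0,\qquad|\lambda-f(\tau)|\le e^{-10\ell J}.
\end{equation}
\end{prop}
\begin{proof}
By \eqref{lip} and \eqref{tail}, $|\cos(\pi N\beta_1)|\le Y^2(R_1/R_3)^N$. Since $N>Z\ge Y^2$, we obtain \eqref{rho} from \eqref{cos} and \eqref{ratio}. The denominator of $\tau$ divides $2N$. By \eqref{beta1}, both $\beta_1-1/2$ and $\tau$ lie in $[-r_0,r_0]$, and then \eqref{fbound} gives the bound on $|\lambda-f(\tau)|$. Since $f(0)=-1$, Lemma \ref{sep} shows that $\tau\ne0$.
\end{proof}

\subsection{Common zeros}
The first condition in \eqref{rho} is unchanged when $N$ is multiplied by an odd number. So the leading term of \eqref{lip} does not stop $\lambda$ from being a zero of many Eulerian polynomials, and we bring in the second term.

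\begin{prop}\label{mult}
Let $\lambda$ be small. The number of $N\in(Z,X]$ with $A_{N-1}(\lambda)=0$ is $O(\ell Y^2)$, with an absolute implied constant.
\end{prop}
\begin{proof}
Let $\mathcal S$ be the set of these $N$. We may assume it is non-empty, with greatest element $N^*$. Distinct fractions with denominators at most $2X$ differ by at least $1/(4X^2)$, so the number $\rho$ in \eqref{rho} is the same for all $N\in\mathcal S$. Therefore
\[
|\cos(\pi N\beta_1)|\le\pi N|\beta_1-\rho|\le\pi N(R_1/R_3)^{N^*}\qquad(N\in\mathcal S).
\]
Multiplying \eqref{lip} by $R_3^N$ and using \eqref{tail}, we find
\[
|\cos(\pi N\beta_3)|\le\pi N(R_1/R_3)^{N^*-N}+Y^2(R_3/R_5)^N.
\]
Put $\Delta(N):=\min\{N,N^*-N\}$. By \eqref{cos} and \eqref{ratio} there is a rational number $\sigma_N$ with
\begin{equation}\label{sigma}
N\sigma_N\in\Z+1/2,\qquad|\beta_3-\sigma_N|\le3e^{-3\Delta(N)/Y^2}.
\end{equation}

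There are $O(\ell Y^2)$ values of $N$ with $\Delta(N)\le\ell Y^2$. The rest of $\mathcal S$ is covered by $O(\ell)$ sets
\[
\mathcal S_T:=\{N\in\mathcal S\ :\ T<\Delta(N)\le2T\},\qquad T\ge\ell Y^2,
\]
and each $\mathcal S_T$ lies in the union of two intervals of length $T$. So it is enough to show that any two elements $N<N'$ of $\mathcal S_T$ satisfy
\begin{equation}\label{gap}
g:=N'-N\ge T/(2Y^2).
\end{equation}

The error in \eqref{sigma} is at most $3X^{-3}$ for both $N$ and $N'$, so $\sigma_N=\sigma_{N'}$. Call this number $\sigma$. Then $g\rho$ and $g\sigma$ are integers. Each of
\[
\alpha:=2\sin\pi(\sigma-\rho),\qquad\alpha':=2\sin\pi(\sigma+\rho)
\]
therefore has the form $\zeta+\zeta^{-1}$ with $\zeta^{4g}=1$. They are algebraic integers in a field of degree at most $2g$, and all their conjugates lie in $[-2,2]$. The relation $\cot\pi\beta_1=3\cot\pi\beta_3$ is equivalent to
\[
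2\sin\pi(\beta_3-\beta_1)=\sin\pi(\beta_3+\beta_1),
\]
and so
\[
|2\alpha-\alpha'|\le6\pi\bigl(|\beta_1-\rho|+|\beta_3-\sigma|\bigr)\le24\pi e^{-3T/Y^2}\le e^{-2T/Y^2}.
\]
If $2\alpha\neq\alpha'$, then taking the norm shows $|2\alpha-\alpha'|\ge6^{-2g}$, and \eqref{gap} follows.

It remains to rule out $2\alpha=\alpha'$. In that case all conjugates of $\alpha$ lie in $[-1,1]$, and since its norm is an integer, $\alpha$ is $0$ or $\pm1$. If $\alpha=0$ then $\sigma\pm\rho\in\Z$, so $2\rho\in\Z$. This contradicts $0<|\rho-1/2|<1/2$. If $\alpha=\pm1$ then $\sigma-\rho\in\Z\pm1/6$ and $\sigma+\rho\in\Z+1/2$. Hence $6\rho$ and $6\sigma$ are integers with odd sum, and one of $\rho$, $\sigma$ lies in $\frac13\Z$. This is impossible because $N\rho$ and $N\sigma$ both lie in $\Z+1/2$.
\end{proof}

\section{Algebraic points near the graph of $f$}\label{count}

Let $\mathcal T$ be the set of rational numbers $\tau\in[-r_0,r_0]$, with denominator at most $2X$, such that $|\lambda-f(\tau)|\le e^{-10\ell J}$ for some small $\lambda$.

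\begin{theorem}\label{points}
The set $\mathcal T$ has fewer than $J$ elements.
\end{theorem}

For the proof put
\[
L_1:=D^2Y^2\ell,\qquad L_2:=D^2Y^3,\qquad U:=YL_1=\ell L_2=D^2Y^3\ell.
\]
Then
\begin{equation}\label{rel}
L_1L_2=D^2Y^2U\le e^U,\qquad J=Y^2L_2^2U,\qquad(5L_1)^{L_1}\le e^{3U},\qquad(L_2+1)^{L_2}\le e^U,
\end{equation}
where the third relation uses $5L_1\le D^3\le e^{3Y}$. We work with polynomials
\begin{equation}\label{P}
P(u,v)=\sum_{a=0}^{L_1-1}\sum_{b=0}^{L_2-1}p_{ab}\,u^av^b,\qquad p_{ab}\in\Z,\quad|p_{ab}|\le e^U,
\end{equation}
and the associated functions $F(\theta):=P(f(\theta),\theta)$. By \eqref{fbound},
\begin{equation}\label{Fbound}
|F(\theta)|\le L_1L_2e^Ue^{8YL_1}\le e^{10U}\qquad(|\theta|\le r_1).
\end{equation}
The first lemma constructs an auxiliary function that is small on a whole disc, in the manner of Waldschmidt \cite{Wal}.

\begin{lemma}\label{aux}
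There is a non-zero $P$ of the form \eqref{P} such that $|F(\tau)|\le e^{-4\ell J}$ for all $\tau\in\mathcal T$.
\end{lemma}
\begin{proof}
Write $F(\theta)=\sum_{m\ge0}F_m\,(\theta/r_1)^m$. The $F_m$ are real linear forms in the $p_{ab}$, and $|F_m|\le e^{10U}$ by \eqref{Fbound}. Put $m_0:=100DYU$ and cut $[-e^{10U},e^{10U}]^{m_0}$ into at most
\[
e^{23DUm_0}=e^{2300D^2YU^2}
\]
cubes of side at most $e^{-12DU}$. The number of polynomials \eqref{P} with all $p_{ab}\ge0$ is at least $e^{UL_1L_2}=e^{D^2Y^2U^2}$, which is larger. So two of them have their vectors $(F_0,\dots,F_{m_0-1})$ in the same cube. Their difference $P$ is non-zero, has the form \eqref{P}, and satisfies $|F_m|\le e^{-12DU}$ for $m<m_0$. With the bound on $r_0/r_1$ in \eqref{fbound},
\begin{equation}\label{Fsmall}
|F(\theta)|\le m_0e^{-12DU}+4Ye^{10U-25DU}\le e^{-11DU}\qquad(|\theta|\le r_0).
\end{equation}

Let $\tau\in\mathcal T$ have denominator $q$, and let $\lambda$ be a corresponding small number. Both $\lambda$ and $f(\tau)$ lie in the disc $|u|\le e^{8Y}$, where $|\partial P(u,\tau)/\partial u|\le e^{11U}$. Hence
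\begin{equation}\label{close}
|P(\lambda,\tau)-F(\tau)|\le e^{11U-10\ell J}\le e^{-4\ell J}\le e^{-11DU}.
\end{equation}
The number $q^{L_2}P(\lambda,\tau)$ is an algebraic integer. We have $q^{L_2}\le e^{2U}$, and
\[
|q^{L_2}P(\lambda',\tau)|\le e^{4U}\max\{1,|\lambda'|\}^{L_1}
\]
for each conjugate $\lambda'$ of $\lambda$. By \eqref{small}, \eqref{Fsmall} and \eqref{close}, its norm from $\Q(\lambda)$ has absolute value at most
\[
|P(\lambda,\tau)|\,e^{4DU}M(\lambda)^{L_1}\le2e^{-11DU}e^{6DU}<1.
\]
Therefore $P(\lambda,\tau)=0$, and the lemma follows from \eqref{close}.
\end{proof}

Next we show that $F$ cannot be small everywhere. The function $f$ has period $1$, so the values of $F$ at integer translates of a point are values of a polynomial in one variable. This allows the coefficients of $P$ to be recovered by interpolation. The use of repeated values of a transcendental function in estimates of this kind is familiar from \cite{CP}.

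\begin{lemma}\label{lower}
If $P$ in \eqref{P} is non-zero, then $|F(k+it)|\ge e^{-4U}$ for some integer $k$ with $0\le k<L_2$ and some $t\in[1/5,2/5]$.
\end{lemma}
\begin{proof}
Suppose a polynomial of degree less than $L$ is bounded by $\mu$ at $L$ points that have absolute value at most $\Gamma$ and mutual distances at least $\kappa$. By Lagrange's formula, its coefficients are bounded by
\begin{equation}\label{lag}
L\left(\frac{1+\Gamma}\kappa\right)^{L-1}\mu.
\end{equation}
For $0\le m<L_1$ define $t_m$ by $\tanh\pi t_m=3/5+m/(5L_1)$. Then $t_m\in[1/5,2/5]$. The points
\[
u_m:=f(it_m)=-\exp(\pi i\tanh\pi t_m)
\]
lie on the unit circle, with mutual distances at least $2/(5L_1)$. Let $\mu$ be the maximum of $|F(k+it_m)|$ over $0\le k<L_2$ and $0\le m<L_1$.

Write $P(u,v)=\sum_bP_b(u)v^b$. By periodicity, $P(u_m,k+it_m)=F(k+it_m)$. Applying \eqref{lag} to $P(u_m,v)$ gives $|P_b(u_m)|\le(L_2+1)^{L_2}\mu$. Applying it again to $P_b(u)$, and using \eqref{rel}, gives
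\[
|p_{ab}|\le(5L_1)^{L_1}(L_2+1)^{L_2}\mu\le e^{4U}\mu.
\]
Some $p_{ab}$ is a non-zero integer, so $\mu\ge e^{-4U}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{points}]
Suppose $\tau_1,\dots,\tau_J$ are distinct elements of $\mathcal T$, and take $P$ from Lemma \ref{aux}. Let $\Lambda$ be the polynomial of degree less than $J$ that agrees with $F$ at these points. Their mutual distances are at least $1/(4X^2)$, and $|\theta-\tau_j|\le1$ for $|\theta|\le r_1$. Lagrange's formula therefore gives
\[
|\Lambda(\theta)|\le J(4X^2)^Je^{-4\ell J}\le e^{-J}\qquad(|\theta|\le r_1).
\]
The function $F-\Lambda$ vanishes at each $\tau_j$ and is bounded by $2e^{10U}$ on $|\theta|\le r_1$. Put $w:=\theta/r_1$ and $w_j:=\tau_j/r_1$. By the maximum principle,
\[
|F(\theta)-\Lambda(\theta)|\le2e^{10U}\prod_{j=1}^J\left|\frac{w-w_j}{1-w_jw}\right|\qquad(|w|\le1).
\]
For $|w|\le1/2$ we have
\[
1-\left|\frac{w-w_j}{1-w_jw}\right|^2=\frac{(1-|w|^2)(1-w_j^2)}{|1-w_jw|^2}\ge\frac{1-|w|}{1+|w|}\,(1-w_j^2)\ge\frac1{12Y},
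\]
so each factor in the product is at most $e^{-1/(24Y)}$. Hence
\begin{equation}\label{disc}
\log|F(\theta)|\le11U-\frac J{24Y}\qquad(|\theta|\le r_1/2).
\end{equation}

We carry this bound over to the points in Lemma \ref{lower}. On the half-plane $\Im\theta\ge1/10$ we have $|\tan\pi\theta|\le\coth(\pi/10)$, and so $|f(\theta)|\le e^{11}$. Also $|\theta+i|\ge\max\{1,|\theta|\}$ there. Thus
\[
\Phi(\theta):=F(\theta)/(\theta+i)^{L_2}
\]
is holomorphic on this half-plane and bounded by $L_1L_2e^{U+11L_1}\le e^{11U}$. The boundary segment $\Im\theta=1/10$, $|\Re\theta|\le1/10$ lies in the disc of \eqref{disc}. Let $\omega(\theta)$ be the harmonic measure of this segment. The two-constants theorem gives
\[
\log|\Phi(\theta)|\le11U-\omega(\theta)\frac J{24Y}\qquad(\Im\theta>1/10).
\]
For integers $0\le k<L_2$ and $t\in[1/5,2/5]$,
\[
\omega(k+it)=\frac1\pi\int_{-1/10}^{1/10}\frac{t-1/10}{(k-x)^2+(t-1/10)^2}\,dx\ge\frac1{160L_2^2}.
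\]
Since $|k+it+i|\le L_2+1$, it follows from \eqref{rel} that
\[
\log|F(k+it)|\le12U-\frac J{3840\,YL_2^2}=\left(12-\frac Y{3840}\right)U.
\]
For large $X$ this is less than $-4U$, contradicting Lemma \ref{lower}.
\end{proof}

\section{The exceptional set}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $Z<N\le X$ and $A_{N-1}^*$ is reducible. By Theorem \ref{big}, $A_{N-1}^*$ has a monic irreducible factor $G$ of degree $d\le D$, and $G(-1)\ne0$. By Proposition \ref{value},
\[
\log M(G)\le D(Y+c_0)\le2DY,
\]
and $G$ has a zero $\lambda$ with $\bigl|\log|\lambda|\bigr|\le2(Y+c_0)\le\pi Y$. So $\lambda$ is small, and Proposition \ref{locate} attaches to it an element $\tau$ of $\mathcal T$.

By Theorem \ref{points} there are fewer than $J$ possibilities for $\tau$. By Lemma \ref{sep} and \eqref{tau}, each $\tau$ comes from at most one $\lambda$. By Proposition \ref{mult}, each $\lambda$ comes from $O(\ell Y^2)$ values of $N$. Adding the values $N\le Z$, we see that the number of $n\le X$ with $A_n^*$ reducible is at most
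\[
Z+1+O(J\ell Y^2)=O\bigl(D^6Y^{13}\ell^2\bigr)=O_\ee\bigl((\log X)^{14+7\ee}\bigr).
\]
Since $\ee\in(0,1)$ was arbitrary, the theorem is proved.
\end{proof}

The proof also isolates what is missing for Conjecture \ref{conj}. Take $X=N$ in Proposition \ref{locate}. If $N$ is large and $A_{N-1}^*$ is reducible, then there are a small $\lambda$ and an integer $j$ with
\begin{equation}\label{last}
\left|\frac1\pi\arctan\left(\frac{\log|\lambda|}\pi\right)-\frac j{2N}\right|\le\exp\left(-\frac{cN}{(\log\log N)^2}\right),
\end{equation}
where $c>0$ is absolute. A lower bound for the left side that excluded \eqref{last} would prove the conjecture for all sufficiently large $n$. We do not know such a bound even for a fixed $\lambda$. Can \eqref{last} hold for infinitely many $N$?

\end{document}
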